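\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\V}{\mathbb V}
\newcommand{\T}{\mathbb T}
\newcommand{\qi}{\mathbf i}
\newcommand{\qj}{\mathbf j}
\newcommand{\qk}{\mathbf k}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bt}{\mathbf t}
\newcommand{\bw}{\mathbf w}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\sC}{\mathsf C}
\newcommand{\eps}{\epsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\tr}{\operatorname{tr}}
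\newcommand{\re}{\operatorname{Re}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\begin{document}

\title[Endpoint restriction estimates]{Endpoint Restriction Estimates Using a Superharmonic Energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p=2n/(n-1)$. We show that, in every dimension $n\ge2$, the $p$th power of the $L^p\to L^p(B_R)$ norm of the extension operator for the paraboloid equals $(2\pi)^n\log R+O(1)$. We also prove the sharp bound $O(\log R)$ for every compact smooth hypersurface with definite second fundamental form, which gives the restriction conjecture for all such hypersurfaces. The proof develops the quaternionic Monge--Amp\`ere method that OpenAI introduced for the wave equation.
\end{abstract}
\maketitle

\section{Introduction}
For $n\ge2$ and a function $f$ on the unit ball $B^{n-1}\subset\R^{n-1}$, consider
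\[
 Ef(x',x_n)=\int e^{i(x'\cdot\xi+x_n|\xi|^2)}f(\xi)\,d\xi .
\]
Throughout the paper, $p$ is the critical exponent $2n/(n-1)$. Stein's restriction conjecture states that
\begin{equation}\label{eq:conj}
 \|Ef\|_{L^q(\R^n)}\le C_{n,q}\|f\|_{L^q(B^{n-1})}\qquad\text{for }q>p.
\end{equation}
Partial ranges were obtained by polynomial partitioning \cite{Guth,HZ} and by two-ends incidence estimates \cite{WW,W1}. The full range follows from OpenAI's proof of the local smoothing conjecture \cite{OAI}. At $q=p$ the estimate fails, and what remains is to find the growth of
\[
 \cM(R)=\sup\Bigl\{\int_{B_R}|Ef|^p:\ \|f\|_{L^p(B^{n-1})}\le1\Bigr\}.
\]
We determine it up to a bounded error.

\begin{theorem}\label{thm:main}
For every $n\ge2$ there is a constant $C_n$ such that
\[
 \bigl|\cM(R)-(2\pi)^n\log R\bigr|\le C_n\qquad\text{for all }R\ge2.
\]
\end{theorem}

The order of growth does not depend on the surface being a quadric. For a hypersurface $\Sigma\subset\R^n$ with surface measure $d\Sigma$, let $E_\Sigma f(x)=\int_\Sigma e^{ix\cdot\xi}f(\xi)\,d\Sigma(\xi)$.

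\begin{theorem}\label{thm:general}
Let $n\ge2$, and let $\Sigma\subset\R^n$ be a compact $C^\infty$ hypersurface, possibly with boundary, whose second fundamental form is definite at every point. Then
\begin{equation}\label{eq:general}
 \int_{B_R}|E_\Sigma f|^p\le C_\Sigma(\log R)\,\|f\|_{L^p(\Sigma)}^p\qquad\text{for all }R\ge2 .
\end{equation}
Consequently, $E_\Sigma$ is bounded from $L^q(\Sigma)$ to $L^q(\R^n)$ for every $q>2n/(n-1)$.
\end{theorem}

Stationary phase, applied to a bump function, shows that the factor $\log R$ in \eqref{eq:general} cannot be reduced.

\subsection{Relation to other results}
X.~Wang \cite{W1} proved \eqref{eq:conj} for $n\ge5$ above a threshold of the form $2+\frac{2.586\ldots}{n}+O(n^{-2})$. Wang and Wu \cite{WW} reached $q>\frac{154n+6}{77n-95}$ for general surfaces with definite second fundamental form. For $n=3$, OpenAI \cite{OAI3} proved the whole range $q>3$ for smooth positively curved surfaces.

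The later manuscript \cite{OAI} treats all dimensions; our description of it follows the exposition \cite{W2}. Its central result is an $L^p$ estimate for waves of frequency $R$. The $p$th power of the constant in that estimate is $O((\log R)^2)$, while the focusing example forces only $\log R$ \cite[Theorem~1.2]{W2}. The proof uses the algebraic structure of the wave equation.

For $n=2$, the bound \eqref{eq:general} goes back to H\"ormander \cite{Hor}. As far as we know, it is new for every $n\ge3$, even for the paraboloid and the sphere, and the last assertion of Theorem~\ref{thm:general} is new for general $\Sigma$ when $n\ge4$. Some loss at the endpoint persists even in restricted weak-type estimates \cite{BCSS,Ach}.

Stein's conjecture is also made for surfaces with nonzero principal curvatures of both signs. We have not been able to treat that case; the obstacle is noted after Lemma~\ref{lem:model}. For such surfaces in $\R^3$, the best range known to us is $q>22/7$ \cite{DW,GLX}.

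\subsection{Notation and conventions}
We put $d=n-1$, so that $p/2=1+1/d$, and we fix $N=5d+2$. We write $A\lesssim B$ for $A\le CB$. The constant may depend on $n$ and on the objects fixed in the statement at hand, but not on the scales $R,L,s,\sigma$. The ball of radius $r$ about the origin is $B_r$, in any dimension, and $\jp x=(1+|x|^2)^{1/2}$. For a real symmetric matrix $\Gamma$ we write $\Gamma[x]=x\cdot\Gamma x$. The quaternion units are $\qi,\qj,\qk$. The complex unit $i$ is a separate scalar that commutes with them.

\subsection{Strategy of the proof}
We begin with the ideas that we take from \cite{OAI}. Each of the $n$ space-time variables receives two auxiliary variables, so that time becomes a point $\bt\in\R^3$ and space becomes $(\R^3)^d$. A Gaussian filter extends the squared modulus of a wave to a density $\mu_\bt$, which is an entry of a positive, conserved quaternionic matrix field. One solves a quaternionic Monge--Amp\`ere equation with right-hand side $\mu_\bt$, and the conservation law controls the Laplacian in $\bt$ of the associated energy $F(\bt)$. A real precedent is Serre's compensated integrability \cite{Serre}. Lemma~\ref{lem:ibp}, Proposition~\ref{prop:super} and the quadratic case of Section~\ref{subsec:currents} are versions of these ideas for the Schr\"odinger equation. We prove them in full and do not use the results of \cite{OAI}.

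In \cite{OAI} the equation is solved on a domain bounded by a wall. The energy is compared at two points near the time axis by moving away from the axis and back, and each passage costs a logarithm. We make three additions.
\begin{itemize}
\item[(i)] We remove the wall. The energy is then superharmonic, and it has a logarithmic singularity along the time axis whose strength is at least a fixed multiple of $\Psi(t)=\|e^{it\Delta/2}g\|_p^p$. Thus $F$ dominates the Newtonian potential of a multiple of $\Psi(t)\,dt$, and only one logarithm is lost.
\item[(ii)] We bound the energy from above and below with the same leading constant. For smooth $g$ supported in $B^{n-1}$ with $\|g\|_p\le1$, and for small $s$, this gives
\[
 \int_\R\frac{\Psi(t)}{\sqrt{t^2+s^2}}\,dt\le2\log\frac1s+C.
\]
If $g$ nearly attains $\cM(R)$, then $\Psi$ cannot drop much on $|t|\le c/R$. This interval therefore accounts for all but $2\log R+O(1)$ of the right-hand side, and Theorem~\ref{thm:main} follows.
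\item[(iii)] For a general surface we construct a matrix field that is exactly conserved but only approximately positive. Convolution with a slowly decaying kernel makes it exactly positive. This gives Theorem~\ref{thm:general}.
\end{itemize}

Apart from textbook facts, the endpoint estimates use one outside result, the existence theorem of Alesker (Lemma~\ref{lem:alesker}). Section~\ref{sec:prelim} sets up the tools, Section~\ref{sec:energy} studies the energy, and Section~\ref{sec:proof} proves the two theorems.

\section{Preliminaries}\label{sec:prelim}
\subsection{The quaternionic Hessian}
Let $(e_0,e_1,e_2)=(1,\qi,\qj)$, identify $\R^3$ with their span in $\HH$, and put $\V=(\R^3)^d\subset\HH^d$. A point of $\V$ is a column $\bx=x+\qi y+\qj z$ with $x,y,z\in\R^d$. We write $P=(y,z)$ and
\[
 \omega(\bx)=\jp\bx^{-3d-1}.
\]

A Hermitian quaternionic $d\times d$ matrix $M$ acts on $\HH^d\cong\R^{4d}$ as a symmetric map. It has $d$ real eigenvalues, each repeated four times, and their product is the Moore determinant $\det M$. Put $\jp{A,B}=\re\tr(AB)$. The corresponding facts for real matrices show that $\det^{1/d}$ is concave on positive semidefinite matrices, and that for $A,B\ge0$
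\begin{equation}\label{eq:matrix}
 \det(A+B)\ge\det A+\det B,\qquad \jp{A,B}\ge d\,(\det A\det B)^{1/d}.
\end{equation}
At $M>0$ the differential of $\det$ is $\jp{\sC(M),\cdot\,}$, where $\sC(M)=(\det M)M^{-1}$.

Let $\partial_{j\alpha}$ be the derivative in the $e_\alpha$-component of $\bx_j$. For a real function $u$ and an $\HH^d$-valued function $J$, define
\[
 (Du)_j=\sum_\alpha e_\alpha\partial_{j\alpha}u,\quad
 D^*J=\sum_{j,\alpha}\bar e_\alpha\partial_{j\alpha}J_j,\quad
 (Hu)_{jl}=\sum_{\alpha,\alpha'}e_\alpha\bar e_{\alpha'}\partial_{j\alpha}\partial_{l\alpha'}u .
\]
The matrix $Hu$ is Hermitian, $\tr Hu=\Delta u$, and $H|\bx|^2=6I$. For Hermitian $S$,
\begin{equation}\label{eq:pairing}
 \jp{S,Hu}=\sum\bar e_\alpha S_{jl}e_{\alpha'}\,\partial_{j\alpha}\partial_{l\alpha'}u,
\end{equation}
because the sum on the right equals its own conjugate. If the real Hessian $\nabla^2u$ is $\bw\otimes\bw$ with $\bw\in\V$, then $Hu=\bw\bw^*$. Hence $\nabla^2u\ge0$ implies $Hu\ge0$.

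A continuous function is \emph{plurisubharmonic} if $Hu\ge0$ in the sense of distributions. Equivalently, it is a subsolution for each of the constant-coefficient elliptic operators $\jp{A,H\cdot}$ with $A>0$. In particular, the maximum of two plurisubharmonic functions is plurisubharmonic.

Let $\T_L=\V/L\mathbb Z^{3d}$.

\begin{lemma}[Integration by parts]\label{lem:ibp}
Let $u\in C^\infty(\T_L)$ and $\eps>0$, and suppose that $M=\eps I+Hu>0$. Put $\sC=\sC(M)$ and $\cL=\jp{\sC,H\cdot}$. Then, for real $\phi,\psi\in C^\infty(\T_L)$,
\[
 \int(D\phi)^*\,\sC\,D\psi=-\int\phi\,\cL\psi .
\]
In particular, the quaternion on the left is real and is symmetric in $\phi$ and $\psi$.
\end{lemma}
\begin{proof}
By \eqref{eq:pairing}, it is enough to show that $D^*$ annihilates the columns of $\sC$. At a given point, $D^*\sC$ is linear in the symmetric tensor $\nabla^3u$, so we may assume that $\nabla^3u=\bw^{\otimes3}$. Then $\partial_{j\alpha}M=w_{j\alpha}\bw\bw^*$, and
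\[
 D^*\sC=\frac{d}{d\theta}\Big|_{\theta=0}\bw^*\sC(M+\theta\bw\bw^*).
\]
Put $c=1+\theta\,\bw^*M^{-1}\bw$, a real number. We have $\det(M+\theta\bw\bw^*)=c\det M$ and $\bw^*(M+\theta\bw\bw^*)^{-1}=c^{-1}\bw^*M^{-1}$. So the derivative is zero.
\end{proof}

\begin{lemma}[Alesker]\label{lem:alesker}
Let $G>0$ be a smooth function on $\T_L$ with mean $\eps^d$. There is a smooth function $u$, unique up to an additive constant, such that
\[
 \eps I+Hu>0,\qquad\det(\eps I+Hu)=G .
\]
Modulo constants, $u$ depends smoothly on $G$, with derivative $\cL^{-1}$.
\end{lemma}

The main theorem of \cite{Ale}, applied to the flat torus $\HH^d/L\mathbb Z^{4d}$, states that for every smooth $G>0$ there are a constant $c>0$ and a smooth $u$ with $\eps I+Hu>0$ and $\det(\eps I+Hu)=cG$. There $H$ is formed with all four units $1,\qi,\qj,\qk$. By the maximum principle, $u$ is unique up to a constant. So if $G$ does not depend on the $\qk$-components, neither does $u$. Lemma~\ref{lem:ibp} with $\phi=1$ shows that $\int\det(\eps I+\theta Hu)$ is constant for $0\le\theta\le1$, whence $c=1$. The last assertion of the lemma is the implicit function theorem in H\"older spaces.

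\subsection{Radial potentials}\label{subsec:radial}
If $\phi$ depends only on $r=|\bx|$, the eigenvalues of $H\phi$ are $3\phi'/r$, taken $d-1$ times, and $\phi''+2\phi'/r$. For $\phi_*=-(1+\jp\bx)^{-1}$ we have $\phi_*'/r\sim\jp r^{-3}$ and $\phi_*''+2\phi_*'/r=(\phi_*'/r)(2\jp r^{-1}+\jp r^{-2})$. Thus
\begin{equation}\label{eq:phistar}
 H\phi_*>0,\qquad\det H\phi_*\sim\omega .
\end{equation}

If $V$ depends only on $r=|P|$, the eigenvalues of $HV$ are $2V'/r$, taken $d-1$ times, and $V''+V'/r$. For example, $H|P|\ge|P|^{-1}I$.

A \emph{profile} is a smooth radial function $\beta\ge0$ on $\R^{2d}$ with $\beta(0)>0$, $\int\beta=1$ and $\beta\lesssim\jp P^{-2d-1}$. For $\sigma>0$ put $\beta_\sigma(P)=\sigma^{-2d}\beta(P/\sigma)$ and
\[
 V_\sigma(P)=\log\sigma+\int_0^{|P|}\Bigl(\int_{B_r}\beta_\sigma\Bigr)^{1/d}\frac{dr}r .
\]
This function is smooth and plurisubharmonic, and with $\kappa_d=(2\pi)^d/d!$,
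\begin{equation}\label{eq:V}
 \det HV_\sigma=\kappa_d\beta_\sigma,\qquad V_\sigma=\log(\sigma+|P|)+O(1).
\end{equation}
We set $c_d=\frac d{d+1}\kappa_d^{-1/d}$.

\subsection{Currents}\label{subsec:currents}
Write $\bt\in\R^3$ as $t+\tau$ with $t\in\R$ and $\tau\in\R\qi+\R\qj$, and put $s=|\tau|$. The \emph{axis} is the line $s=0$. The derivatives in $\bt$ are $\partial_0,\partial_1,\partial_2$.

\begin{definition}
A \emph{current} is a smooth field of Hermitian $n\times n$ matrices
\[
 A=\begin{pmatrix}\mu&J^*\\J&S\end{pmatrix}\qquad\text{on }\{s>0\}\times\V,
\]
with $\mu$ scalar, such that
\begin{equation}\label{eq:conserv}
 \partial_\alpha\mu=-\re\bigl((D^*J)e_\alpha\bigr),\qquad
 \Delta_\bt\mu=\sum\partial_{j\alpha}\partial_{l\alpha'}(\bar e_\alpha S_{jl}e_{\alpha'}).
\end{equation}
We require $A$ and each of its derivatives to be $O(\omega(\bx))$, locally uniformly in $\bt$. The quadratic form of $A$ at $(a_0,a)\in\HH\times\HH^d$ is denoted by $A[a_0,a]$. The current is \emph{positive} if $A\ge0$.
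\end{definition}

We attach a current to the wave
\[
 \cU_tf(x)=\int e^{ix\cdot\xi}f_t(\xi)\,d\xi,\qquad f_t=e^{-ith}f,
\]
in two situations. In the first, $h=|\xi|^2/2$ and $f$ is a Schwartz function. In the second, $h$ is smooth with $\nabla^2h>0$ on $\overline{B_2}$, and $f\in C_c^\infty(B_1)$.

Let $v=v(\xi,\eta)$ and $\Gamma=\Gamma(\xi,\eta)$ be the averages of $\nabla h$ and $\nabla^2h$ over the segment from $\eta$ to $\xi$. Then
\begin{equation}\label{eq:secant}
 v\cdot(\xi-\eta)=h(\xi)-h(\eta),\qquad\Gamma(\xi-\eta)=\nabla h(\xi)-\nabla h(\eta).
\end{equation}
The first identity writes $|\cU_tf|^2$ as a superposition of freely transported functions; compare the Wigner transforms in \cite{BGNO}. Let $\Delta_\Gamma=\sum_{j,l,\alpha}\Gamma_{jl}\partial_{j\alpha}\partial_{l\alpha}$, and define
\[
 m(\bt,\bx)=\bigl(e^{s\Delta_\Gamma/4}m_0\bigr)(\bx-\bt v),\qquad m_0(\bx)=e^{ix\cdot(\xi-\eta)}\delta_0(P).
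\]
Let $Y$ be the column of constant-coefficient operators $Y=v-\frac1{4s}\Gamma D\,\bar\tau$. We define $A_f$ by
\[
 (\mu,J,S)=\iint\Bigl(m,\ Ym,\ \bigl(YY^*+\tfrac1{4s}\Gamma\bigr)m\Bigr)f(\xi)\overline{f(\eta)}\,d\xi\,d\eta .
\]
Here $*$ conjugates quaternion units only. Exchanging $\xi$ and $\eta$ replaces $i$ by $-i$ in the integrand, so the integrals contain no $i$.

The units $\tau/s$, $\qk\tau/s$, $\qk$ multiply like $\qi,\qj,\qk$. After a rotation of the $(y,z)$ coordinates we may therefore assume that $\tau=s\qi$ in any computation at a fixed $\bt$. We then use the variables
\begin{gather*}
 X=\frac{s\nabla h(\xi)-y}{\sqrt s},\qquad X'=\frac{s\nabla h(\eta)-y}{\sqrt s},\qquad Z=\frac z{\sqrt s},\\
 \zeta=\sqrt s\Bigl(v-\frac{\nabla h(\xi)+\nabla h(\eta)}2\Bigr),\qquad
 b_0=a_0+\frac{y\cdot a}s,\qquad b=\frac a{\sqrt s},
\end{gather*}
where $y\cdot a=\sum y_ja_j$. For $q,q'\in\HH$ let $\mathcal N(q+iq')=|q|^2-|q'|^2+2i\re(\bar qq')$, the complex-bilinear extension of $|q|^2$. Put $q_X=b_0-\frac12\qk Z\cdot b+\frac12X\cdot b$ and
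\begin{align*}
 \cK_{\Gamma,\zeta}={}&\frac1{\det\Gamma}\exp\Bigl(-\tfrac14\Gamma^{-1}[X-X']-\Gamma^{-1}\bigl[\tfrac{X+X'}2+\zeta\bigr]-\Gamma^{-1}[Z]\Bigr)\\
 &\times\mathcal N\Bigl(\tfrac12(q_X+q_{X'}+\zeta\cdot b)-\tfrac i2\,\qi\,(q_X-q_{X'})\Bigr).
\end{align*}

\begin{lemma}\label{lem:current}
The field $A_f$ is a current, and for $\tau=s\qi$,
\begin{equation}\label{eq:form}
 A_f[a_0,a]=(\pi s)^{-d}\iint e^{ix\cdot(\xi-\eta)}\,\cK_{\Gamma,\zeta}\,f_t(\xi)\overline{f_t(\eta)}\,d\xi\,d\eta .
\end{equation}
\end{lemma}
\begin{proof}
We have $\partial_\alpha m=T_\alpha m$, where $T_\alpha=-\sum_jv_j\partial_{j\alpha}+\frac14(\partial_\alpha s)\Delta_\Gamma$. Since $D^*\Gamma D=\Delta_\Gamma$, we also have $D^*Y=-\sum_\alpha\bar e_\alpha T_\alpha$. This gives the first equation in \eqref{eq:conserv}. Since $\Delta_\bt s=1/s$,
\[
 \Delta_\bt m=\Bigl(\sum_\alpha T_\alpha^2+\frac{\Delta_\Gamma}{4s}\Bigr)m=D^*\Bigl(YY^*+\frac\Gamma{4s}\Bigr)Dm,
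\]
which gives the second.

Now let $\tau=s\qi$. Then $Y=v+\frac14\Gamma(\qi\nabla_x-\nabla_y-\qk\nabla_z)$ and
\[
 m=\frac{e^{i(x-tv)\cdot(\xi-\eta)}}{(\pi s)^d\det\Gamma}\exp\Bigl(-\frac s4\Gamma[\xi-\eta]-\frac{\Gamma^{-1}[y-sv]+\Gamma^{-1}[z]}s\Bigr).
\]
Hence $Ym=\mathsf Ym$, where $\mathsf Y$ is the function
\[
 \mathsf Y=\frac v2+\frac{y+\qk z}{2s}+\frac{i\,\qi}4\Gamma(\xi-\eta).
\]
Applying $Y$ to $\mathsf Y^*m$ gives $\mathsf Y\mathsf Y^*m+\frac1{8s}(-1+\qk^2)\Gamma m$. So $(YY^*+\frac1{4s}\Gamma)m=\mathsf Y\mathsf Y^*m$, and the quadratic form of the integrand is $m\,\mathcal N(a_0+\mathsf Y^*a)$. By \eqref{eq:secant}, this is \eqref{eq:form}. The formula shows that the entries of $A_f$ are Schwartz functions of $\bx$ that depend smoothly on $\bt$.
\end{proof}

\begin{lemma}[The model kernel]\label{lem:model}
If $(\Gamma,\zeta)$ is replaced in \eqref{eq:form} by $(\Gamma_0,0)$, where $\Gamma_0>0$ does not depend on $\xi$ and $\eta$, then the integral is nonnegative. In particular, $A_f$ is positive when $h=|\xi|^2/2$.
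\end{lemma}
\begin{proof}
Let $\iota\colon\HH\to\mathbb C^2$ be a real-linear isometry with $\iota(\qi q)=i\,\iota(q)$. Expanding $\mathcal N$ gives
\[
 \mathcal N\bigl(\tfrac12(q+q')-\tfrac i2\qi(q-q')\bigr)=\re(\bar qq')+i\re(\bar q\,\qi q')=(\iota q,\iota q')_{\mathbb C^2}.
\]
Therefore
\begin{equation}\label{eq:model}
 \cK_{\Gamma_0,0}=\frac{e^{-\Gamma_0^{-1}[Z]}}{\det\Gamma_0}\Bigl(e^{-\Gamma_0^{-1}[X]/2}\iota q_X,\ e^{-\Gamma_0^{-1}[X']/2}\iota q_{X'}\Bigr)_{\mathbb C^2},
\end{equation}
and the integral is a positive multiple of a squared norm. For $h=|\xi|^2/2$ we have $\Gamma=I$ and $\zeta=0$.
\end{proof}

The construction needs a matrix $\Gamma$ that is positive and also satisfies \eqref{eq:secant}. This is why it does not apply when $\nabla^2h$ is indefinite.

\section{A superharmonic energy}\label{sec:energy}
A \emph{density} is a smooth function $\mu\ge0$ on $\V$ such that $\mu$ and each of its derivatives are $O(\omega)$. Let $L$ be a large integer, and in this section put
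\[
 \eps=L^{-3}\log L .
\]
Let $\mu^L$ be the periodization of $\mu$ on $\T_L$, and let $\nu=\mu^L-L^{-3d}\int\mu$. For $0\le\lambda\le1$ and large $L$ we have $G_\lambda:=\eps^d+\lambda\nu>\lambda\mu^L$. Let $u_\lambda$ be the solution in Lemma~\ref{lem:alesker} for $G_\lambda$, normalized by $\max u_\lambda=0$. The \emph{energy} of $\mu$ is
\[
 \cE(\mu)=\liminf_{L\to\infty}\cE_L(\mu),\qquad\text{where}\quad\cE_L(\mu)=\int_0^1\int_{\T_L}(-u_\lambda)\,\nu\,d\bx\,d\lambda .
\]

The symbol $o(1)$ refers to $L\to\infty$ and is uniform in $\lambda$. Since $\Delta u_\lambda\ge-d\eps$, the mean value inequality at a maximum point, on a ball of radius comparable to $L$, gives
\begin{equation}\label{eq:L1}
 L^{-3d}\int_{\T_L}|u_\lambda|\lesssim\eps L^2,\qquad\text{so}\qquad\int(-u_\lambda)\nu=\int(-u_\lambda)\mu^L+o(1).
\end{equation}
In particular $\cE(\mu)\ge0$.

\begin{proposition}\label{prop:super}
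Let $A$ be a current with $A[a_0,a]\ge\vartheta(\bt)\,\mu\,|a|^2$, where $\mu\ge0$ and $\vartheta\ge0$ is a bounded Borel function. Put $F(\bt)=\cE(\mu(\bt,\cdot))$. Let $\Omega=\{|\bt|<\Lambda,\ s>\delta\}$ with $\Lambda>\delta>0$, and let $\mathfrak h$ and $\mathcal G$ be the harmonic measure and the Green function of $\Omega$ with pole $\bt_0\in\Omega$. Then
\[
 F(\bt_0)\ge\int_{\partial\Omega}F\,d\mathfrak h+d\int_\Omega\mathcal G(\bt)\,\vartheta(\bt)\int_\V\mu(\bt,\bx)^{1+1/d}\,d\bx\,d\bt .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:conserv}, $\int\mu\,d\bx$ does not depend on $\bt$, so $\partial_\alpha\nu=\partial_\alpha\mu^L$. Constants added to $u_\lambda$ do not affect $\cE_L$, and in the following computation we normalize $u_\lambda$ to have mean zero. Then $\partial_\alpha u_\lambda=\lambda\cL^{-1}\partial_\alpha\nu$ and $\partial_\lambda u_\lambda=\cL^{-1}\nu$, where $\cL$ is the operator attached to $u_\lambda$. Since $\cL$ is symmetric,
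\[
 \partial_\alpha\cE_L=-\int_0^1\frac{d}{d\lambda}\Bigl(\lambda\int u_\lambda\,\partial_\alpha\nu\Bigr)d\lambda=-\int u\,\partial_\alpha\mu^L,\qquad u:=u_1 .
\]
From now on $M$, $\sC$ and $\cL$ are attached to $u$. Differentiating again and using \eqref{eq:conserv} and \eqref{eq:pairing}, we get
\[
 \Delta_\bt\cE_L=-\int\jp{S^L,M}+\eps\int\tr S^L+\mathcal Q,\qquad\mathcal Q:=-\sum_\alpha\int\partial_\alpha u\,\partial_\alpha\mu^L .
\]

We compute $\mathcal Q$ in two ways. Put $\mathsf b=\sum_\alpha(D\partial_\alpha u)\bar e_\alpha$. The first equation in \eqref{eq:conserv} gives $\mathcal Q=-\int\re(\mathsf b^*J^L)$. On the other hand $\partial_\alpha\mu^L=\cL\partial_\alpha u$, so $\mathcal Q$ is the trace of the $3\times3$ matrix with entries
\[
 Q_{\alpha\alpha'}=\int(D\partial_\alpha u)^*\,\sC\,D\partial_{\alpha'}u .
\]
This matrix is real and symmetric by Lemma~\ref{lem:ibp}. Hence
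\[
 \int G_1\,\mathsf b^*M^{-1}\mathsf b=\sum_{\alpha,\alpha'}e_\alpha Q_{\alpha\alpha'}\bar e_{\alpha'}=\mathcal Q .
\]

Write $\mathcal Q=2\mathcal Q-\mathcal Q$, and use the first expression for $2\mathcal Q$ and the second for $\mathcal Q$. Since $G_1\ge\mu^L$,
\[
 -\Delta_\bt\cE_L\ge\int\Bigl\langle A^L,\begin{pmatrix}\mathsf b^*M^{-1}\mathsf b&\mathsf b^*\\\mathsf b&M\end{pmatrix}\Bigr\rangle-\eps\int_\V\tr S .
\]
The second matrix in the pairing is positive semidefinite. By the hypothesis on $A$, the pairing is at least $\vartheta\mu^L\tr M\ge d\,\vartheta\,(\mu^L)^{1+1/d}$. Therefore
\[
 -\Delta_\bt\cE_L\ge d\,\vartheta\int_\V\mu^{1+1/d}-o(1)
\]
uniformly on $\overline\Omega$. Apply Green's formula and let $L\to\infty$. Fatou's lemma applies to the boundary term because $\cE_L\ge-o(1)$ uniformly, by \eqref{eq:L1}.
\end{proof}

We next estimate the energy from above. A \emph{barrier} is a smooth function $\phi<0$ on $\V$ with $H\phi>0$, $\det H\phi\gtrsim\omega$ and $|\phi|+\jp\bx|\nabla\phi|\lesssim\jp\bx^{-1}$, with constants that may depend on $\phi$.

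\begin{lemma}\label{lem:barrier}
For every density $\mu$ and every barrier $\phi$,
\[
 \cE(\mu)\le\frac d{d+1}\,\mathcal I,\qquad\text{where}\quad\mathcal I=\int_\V\frac{\mu^{1+1/d}\,|\phi|}{(\det H\phi)^{1/d}} .
\]
\end{lemma}
\begin{proof}
Constants in this proof may depend on $\mu$ and $\phi$. Write $u=u_\lambda$ and $G=G_\lambda$, and identify $\T_L$ with the cube of side $L$ centered at $0$. Let $\chi_L$ be a standard cutoff that equals $1$ on $B_{L/8}$ and is supported in $B_{L/4}$, and put $\phi_L=\chi_L\phi$. Choose $K$ with $\mu\le K^d\det H\phi$. For large $L$,
\begin{equation}\label{eq:phiL}
 H\phi_L\ge\chi_LH\phi-CL^{-3}I,\qquad G\le\det(K\chi_LH\phi)+2\eps^d .
\end{equation}

\emph{Step 1: a pointwise bound.} We claim that
\begin{equation}\label{eq:pointwise}
 -u\le K|\phi_L|+C\eps L^2 .
\end{equation}
We use the Alexandrov--Bakelman--Pucci method, as B\l ocki \cite{Blo} did for the Calabi--Yau equation. View $w=u-K\phi_L$ as a periodic function on $\V$, and let $\bx_0$ be a minimum point. Let $\mathcal C$ be the set of points at which $w+\frac\eps{12}|\cdot-\by|^2$ attains its minimum for some $\by$ with $|\by-\bx_0|\le L$. On $\mathcal C$ we have $|\bx-\bx_0|\le2L$, $w\le\min w+\eps L^2$ and $\nabla^2w+\frac\eps6I\ge0$.

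Thus $M'=Hw+\frac\eps2I\ge0$ on $\mathcal C$, and $M\ge(M'+\frac\eps4I)+K\chi_LH\phi$ for large $L$. By \eqref{eq:matrix} and \eqref{eq:phiL}, $\det(M'+\frac\eps4I)\le2\eps^d$. It follows that $\tr(\nabla^2w+\frac\eps6I)=\tr M'\lesssim\eps$. So the map $\bx\mapsto\bx+\frac6\eps\nabla w$ has bounded Jacobian on $\mathcal C$. It maps $\mathcal C$ onto a ball of radius $L$, whence $|\mathcal C|\gtrsim L^{3d}$. Averaging the inequality $u\le w\le\min w+\eps L^2$ over $\mathcal C$ and using \eqref{eq:L1}, we get $\min w\ge-C\eps L^2$. This is \eqref{eq:pointwise}.

\emph{Step 2: Picone's inequality.} Put $\psi=\eps L^2-\phi_L$, so that $|u|\lesssim\psi$. Expand the nonnegative integral $\int(Du-\frac u\psi D\psi)^*\sC(Du-\frac u\psi D\psi)$ and use Lemma~\ref{lem:ibp}. This gives
\[
 \int\frac{u^2}\psi\,\cL\phi_L\le\int|u|\,\cL u=d\int|u|G-\eps\int|u|\tr\sC .
\]
By \eqref{eq:matrix} and \eqref{eq:phiL},
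\[
 \cL\phi_L\ge d\,\chi_LG^{1-1/d}(\det H\phi)^{1/d}-CL^{-3}\tr\sC .
\]
Since $u^2/\psi\lesssim|u|$ and $\eps L^3\to\infty$, the term $CL^{-3}\tr\sC$ is absorbed. Hence
\[
 \int\chi_L\frac{u^2}\psi\,G^{1-1/d}(\det H\phi)^{1/d}\le\mathcal J:=\int|u|G .
\]

Fix $r\ge1$. On $B_r$ we have $G\to\lambda\mu$ and $\psi\to|\phi|$ uniformly. By \eqref{eq:pointwise}, the complement of $B_r$ contributes at most $C/r+o(1)$ to $\mathcal J$. The Cauchy--Schwarz inequality on $B_r$ now gives
\[
 \mathcal J\le\mathcal J^{1/2}\bigl(\lambda^{1+1/d}\mathcal I+o(1)\bigr)^{1/2}+C/r+o(1).
\]
As $r$ is arbitrary, $\mathcal J\le\lambda^{1+1/d}\mathcal I+o(1)$. Since $G\ge\lambda\mu^L$, for each $\lambda>0$ we obtain $\limsup_L\int|u_\lambda|\mu^L\le\lambda^{1/d}\mathcal I$. These integrals are bounded uniformly in $\lambda$ and $L$ by \eqref{eq:pointwise}. Integrating in $\lambda$ and using \eqref{eq:L1} completes the proof.
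\end{proof}

The next two lemmas concern densities that concentrate near $P=0$. The same constant $c_d$ appears in both.

\begin{lemma}[Upper bound]\label{lem:upper}
Let $\beta$ be a strictly positive profile, and let $r\ge2\sigma>0$. For every density $\mu$,
\[
 \cE(\mu)\le c_d\Bigl(\log\frac r\sigma+C\Bigr)\int_\V\mu^{1+1/d}\,\mathsf w .
\]
Here $\mathsf w$ equals $Cr^2\omega(\bx/r)^{-1/d}$ outside $B_r$, and on $B_r$ it is the minimum of this function and $\beta_\sigma(P)^{-1/d}$. The constant $C$ depends only on $n$ and $\beta$.
\end{lemma}
\begin{proof}
We construct a barrier for $r=1$; the general case follows by dilating the barrier. The function $U(\by)=-\frac12\int_{-5}^5|\by-\theta|^{-1}d\theta$ is subharmonic on $\R^3$, and it equals $\log|(y_1,y_2)|+O(1)$ for $|\by|\le4$. Hence
\[
 \Phi(\bx)=\max\{\log\sigma,\,U(\bx_1),\ldots,U(\bx_d)\}
\]
is negative, Lipschitz and plurisubharmonic. By \eqref{eq:V}, $|\Phi-V_\sigma|<K$ on $B_4$ for some $K$ independent of $\sigma$. For large $|\bx|$ the maximum is attained at an index with $|\bx_j|\sim|\bx|$, so there $|\Phi|+|\bx||\nabla\Phi|\lesssim|\bx|^{-1}$.

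Let $\psi$ be smooth, with $\psi=1$ on $B_2$ and $\psi=-1$ outside $B_3$. Define
\[
 \phi=\max\{\Phi,\,V_\sigma+K\psi\}+K'\phi_*\ \text{ on }B_4,\qquad\phi=\Phi+K'\phi_*\ \text{ outside }B_3 .
\]
The two formulas agree on the overlap. Choose $K'$, independently of $\sigma$, so large that $\phi<0$ and $K\psi+(K'-1)\phi_*$ is plurisubharmonic. Then $H\phi\ge H\phi_*$ and $|\phi|\le\log\frac1\sigma+K'$ everywhere. On $B_2$, the function $\phi$ is smooth and $H\phi\ge HV_\sigma$.

By \eqref{eq:phistar} and the concavity of $\det^{1/d}$, the mollifications of $\phi$ at scales below $1$ are barriers, and their Hessians have determinant $\gtrsim\omega$ uniformly. They converge to $\phi$ in $C^2(\overline{B_1})$. Apply Lemma~\ref{lem:barrier} to them, pass to the limit by dominated convergence, and use \eqref{eq:V}.
\end{proof}

\begin{lemma}[Lower bound]\label{lem:lower}
Let $\beta$ be a compactly supported profile, let $0\le\rho\in C_c(\R^d)$, and let $\delta>0$. If $\sigma$ is small enough in terms of $\beta,\rho,\delta$, then every density $\mu\ge\rho(x)\beta_\sigma(P)$ satisfies
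\[
 \cE(\mu)\ge c_d\Bigl(\int\rho^{1+1/d}-\delta\Bigr)\log\frac1\sigma .
\]
\end{lemma}
\begin{proof}
Let $\rho_r(x)$ be the minimum of $\rho$ on the closed ball of radius $r$ about $x$. Fix $r$ so that $\int\rho_r^{1+1/d}\ge\int\rho^{1+1/d}-\delta/2$. Given $x_0$ and $\lambda$, put $a=(\lambda\rho_r(x_0)/\kappa_d)^{1/d}$ and
\[
 \bar u=a\Bigl(1-\frac{|x-x_0|^2}{r^2}\Bigr)V_\sigma(P)+K(2-|P|)\qquad\text{on }\{|x-x_0|\le r,\ |P|\le1\}.
\]
We claim that $u_\lambda\le\bar u$ if $K$ is large in terms of $\beta,\rho,r$.

On the boundary, $\bar u\ge0\ge u_\lambda$. Suppose that $u_\lambda-\bar u$ has an interior maximum. The term $K|P|$ excludes $P=0$, so at that point $0<M\le\eps I+H\bar u$. The map $M\mapsto M^\sharp=\frac12(M+\qk^{-1}M\qk)$ preserves order, and $\det M^\sharp\ge\det M$ by concavity. This map deletes the $\qi$- and $\qj$-components of the entries. In $H\bar u$, these are exactly the terms with one derivative in $x$ and one in $P$. Therefore
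\[
 M^\sharp\le\Bigl(\eps+\frac{2a|V_\sigma|}{r^2}-\frac K{|P|}\Bigr)I+aHV_\sigma\le aHV_\sigma ,
\]
where we used $|V_\sigma|\lesssim|P|^{-1}$. It follows that $G_\lambda\le a^d\kappa_d\beta_\sigma\le\lambda\mu$ at this point. This contradicts $G_\lambda>\lambda\mu^L$, and the claim is proved.

In particular, $-u_\lambda(x_0,P)\ge a\log\frac1\sigma-C$ for $P$ in the support of $\beta_\sigma$. Multiply by $\rho_r(x_0)\beta_\sigma(P)$, integrate in $x_0$, $P$ and $\lambda$, and use \eqref{eq:L1}.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}
Both proofs use the following approximation. Let $\|f\|_{L^p(B_1)}\le1$ and $\theta=R^{-n-2}$, and let $g$ be the convolution of $f(\cdot/(1-2\theta))$ with a standard mollifier at scale $\theta$. Then
\begin{equation}\label{eq:smooth}
 g\in C_c^\infty(B_1),\qquad\|g\|_p\le1,\qquad\|g\|_{C^k}\le R^{C_k}\quad\text{for every }k.
\end{equation}
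On $B_R$ we have $|Ef-Eg|\lesssim R^{-n-1}$, so $\int_{B_R}|Ef|^p$ and $\int_{B_R}|Eg|^p$ differ by $O(1/R)$. The same holds with any smooth phase in place of $|\xi|^2$.

\subsection{The paraboloid}
For a nonzero $g\in C_c^\infty(B_1)$ we put, in this subsection, $g_t=e^{it\Delta/2}g$ and $\Psi(t)=\|g_t\|_p^p$. The function $\Psi$ is continuous and positive. Completing the square gives $|Eg(x',x_n)|=|2\pi t|^{d/2}|g_t(-tx')|$ with $t=1/(2x_n)$. Since $dp/2=n$,
\begin{equation}\label{eq:conformal}
 \int_{|x_n|\le R}|Eg|^p=\frac{(2\pi)^n}2\int_{|t|\ge1/(2R)}\Psi(t)\,\frac{dt}{|t|}.
\end{equation}

\begin{proposition}\label{prop:potential}
There is $C_1\ge2$, depending only on $n$, such that every nonzero $g$ as in \eqref{eq:smooth} satisfies, with $s=R^{-C_1}$,
\[
 \int_\R\frac{\Psi(t)}{\sqrt{t^2+s^2}}\,dt\le2\log\frac1s+C .
\]
\end{proposition}
\begin{proof}
Take $h=|\xi|^2/2$ and the Schwartz function $f$ for which $\cU_tf=g_t$. The current $A_f$ is positive by Lemma~\ref{lem:model}. Let $F$ be its energy. For $\tau=s\qi$, its density is
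\begin{equation}\label{eq:density}
 \mu=(\pi s)^{-d}e^{-|z|^2/s}\Bigl|\int e^{ix\cdot\xi}e^{-|\sqrt s\,\xi-y/\sqrt s|^2/2}f_t(\xi)\,d\xi\Bigr|^2 .
\end{equation}
Let $\beta(P)=\pi^{-d}e^{-|P|^2}$ and $\sigma=\sqrt s$.

\step{Step 1: the singularity on the axis.}
Let $\bt$ tend to a point $t_1$ of the axis. By \eqref{eq:density}, $\mu/\beta_\sigma\to|g_{t_1}(x)|^2$, uniformly for $P/\sigma$ in a bounded set. Fix $0<\delta<1$. Choose a compactly supported profile $\beta'\le(1+\delta)\beta$, and a continuous function $0\le\rho\le(1-\delta)|g_{t_1}|^2$ with compact support in $\{g_{t_1}\ne0\}$. Then $\mu\ge\rho\beta'_\sigma$ for $\bt$ near $t_1$. As $\delta$ and $\rho$ are arbitrary, Lemma~\ref{lem:lower} gives
\[
 \liminf_{\bt\to t_1}\frac{F(\bt)}{\log(1/s)}\ge\frac{c_d}2\Psi(t_1).
\]

Let $\Psi_0\in C_c(\R)$ satisfy $0\le\Psi_0<\Psi$, and put
\[
 \Pi(\bt)=\frac{c_d}4\int_\R\frac{\Psi_0(t')}{|\bt-t'|}\,dt' .
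\]
This function is harmonic off the axis, and $\Pi(\bt)/\log(1/s)\to\frac{c_d}2\Psi_0(t_1)$ as $\bt\to t_1$. By compactness, $F\ge\Pi$ near any bounded part of the axis. We apply Proposition~\ref{prop:super} with $\vartheta=0$ and a sufficiently thin cylinder removed, and obtain $F(\bt_0)\ge\Pi(\bt_0)-\sup_{|\bt|=\Lambda}\Pi$. Letting $\Lambda\to\infty$ and then $\Psi_0\uparrow\Psi$, we conclude that
\begin{equation}\label{eq:riesz}
 F(s\qi)\ge\frac{c_d}4\int_\R\frac{\Psi(t)}{\sqrt{t^2+s^2}}\,dt\qquad(s>0).
\end{equation}

\step{Step 2: the energy at $s\qi$.}
For $s\le1$, the difference $e^{-|\sqrt s\,\xi-y/\sqrt s|^2/2}-e^{-|y|^2/(2s)}$ and its derivatives in $\xi$ are $O(\sqrt s\,\jp\xi^{N+1}\jp{y/\sqrt s}^{-N})$. Integrating by parts in \eqref{eq:density} and using \eqref{eq:smooth}, we find that at $\bt=s\qi$
\[
 \mu^{1/2}\le\beta_\sigma(P)^{1/2}|g(x)|+\mathsf r,\qquad\mathsf r=R^Cs^{(1-d)/2}\jp x^{-N}\jp{P/\sqrt s}^{-N}.
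\]
Let $\mathsf w$ be the weight in Lemma~\ref{lem:upper} with $r=2$. Since $\mathsf w\lesssim\jp\bx^4$, we have $\int\mathsf r^p\mathsf w\lesssim R^{Cp}s^{1/d}$. Since $\mathsf w\le\beta_\sigma^{-1/d}$ when $|x|\le1$ and $|P|\le1$, we have $\int\beta_\sigma^{p/2}|g|^p\mathsf w\le1+O(s)$.

If $s=R^{-C_1}$ with $C_1$ large, Minkowski's inequality gives $\int\mu^{1+1/d}\mathsf w\le1+O(1/R)$. Lemma~\ref{lem:upper} then gives $F(s\qi)\le\frac{c_d}2\log\frac1s+C$. Together with \eqref{eq:riesz}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For the lower bound, fix $g\in C_c^\infty(B_1)$ with $\|g\|_p=1$. Then $\Psi(t)=1+O(|t|)$. By \eqref{eq:conformal}, the integral of $|Eg|^p$ over $|x_n|\le R/10$ is at least $(2\pi)^n\log R-C$. On the part of this slab outside $B_R$ we have $|x'|\ge5|x_n|$, so $Eg$ decays rapidly there and this part contributes $O(1)$.

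We turn to the upper bound.

\step{Step 1: regular radii.}
Call $R\ge2$ \emph{regular} if $\cM(r)\le(r/R)^{n+1}\cM(R)$ for all $r\ge R$. The function $\cM$ is continuous, and $\cM(r)\lesssim r^n$. So for any $R\ge2$, the function $\cM(r)r^{-n-1}$ attains its maximum over $r\ge R$ at some $R_1$, and $R_1$ is regular. If the upper bound holds at $R_1$, then
\[
 \cM(R)\le(R/R_1)^{n+1}\bigl((2\pi)^n\log R_1+C\bigr)\le(2\pi)^n\log R+C' .
\]
Thus we may assume that $R$ is regular. Choose a nonzero $g$ as in \eqref{eq:smooth} with $\int_{B_R}|Eg|^p\ge\cM(R)-C/R$.

\step{Step 2: short times.}
We claim that, for a small constant $c\le1/2$,
\begin{equation}\label{eq:short}
 \Psi(t)\ge1-C(R|t|)^{1/4}-C/R\qquad(0<|t|\le c/R).
\end{equation}
The reason is that a truncation of $g_t$ is a competitor in the definition of $\cM$.

Put $\delta=(R|t|)^{1/4}$. For $x\in B_{2R}$ let $\mathsf e_x(\xi)=e^{i(x'\cdot\xi+x_n|\xi|^2)}$ and $\ell=1+2tx_n$. The function $e^{it\Delta/2}\mathsf e_x$ is a unimodular constant times $\ell^{-d/2}\mathsf e_{x/\ell}$. Since $Eg_t(x)=\int g\,e^{it\Delta/2}\mathsf e_x$, we get $|Eg_t(x)|=\ell^{-d/2}|Eg(x/\ell)|$. A change of variables gives
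\begin{equation}\label{eq:move}
 \int_{B_R}|Eg|^p\le(1+C\delta)\int_{B_{(1+C\delta)R}}|Eg_t|^p .
\end{equation}

Let $0\le\chi\le1$ be equal to $1$ on $B_{1+\delta}$ and supported in $B_{1+2\delta}$, with $|\partial^\gamma\chi|\lesssim\delta^{-|\gamma|}$. Completing the square gives
\[
 e^{it\Delta/2}(\chi\mathsf e_x)(\xi)=(e^{it\Delta/2}\mathsf e_x)(\xi)\,\bigl(e^{i(t/\ell)\Delta/2}\chi\bigr)\Bigl(\frac{\xi-tx'}\ell\Bigr).
\]
For $|\xi|\le1$, the point $(\xi-tx')/\ell$ lies in the interior of $B_{1+\delta}$. By Taylor's formula in the time variable, the last factor is then $1+O(|t|^{n+1}\delta^{-2n-2-d})=1+O(R^{-n-1})$. Hence $|E(\chi g_t)-Eg_t|\lesssim R^{-n-1}$ on $B_{2R}$.

If $\varphi$ is supported in $B_a$ with $a\ge1$, parabolic rescaling gives $\int_{B_r}|E\varphi|^p\le\cM(a^2r)\|\varphi\|_p^p$; no power of $a$ appears, because $dp=2d+2$. We apply this to $\varphi=\chi g_t$. By \eqref{eq:move} and the regularity of $R$,
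\[
 \cM(R)-C/R\le(1+C\delta)\,\cM\bigl((1+C\delta)R\bigr)\,\Psi(t)\le(1+C'\delta)\,\cM(R)\,\Psi(t).
\]
Since $\cM(R)\ge\cM(2)>0$, this proves \eqref{eq:short}.

\step{Step 3: conclusion.}
Let $s=R^{-C_1}$. By \eqref{eq:short},
\[
 \int_{|t|\le c/R}\frac{\Psi(t)}{\sqrt{t^2+s^2}}\,dt\ge2\log\frac1{Rs}-C .
\]
Subtract this from the inequality of Proposition~\ref{prop:potential}. Since $\sqrt{t^2+s^2}\le(1+C/R)|t|$ for $|t|\ge c/R$, we obtain
\[
 \int_{|t|\ge c/R}\Psi(t)\,\frac{dt}{|t|}\le2\log R+C .
\]
Now \eqref{eq:conformal} gives $\cM(R)\le(2\pi)^n\log R+C$.
\end{proof}

\subsection{From the paraboloid to general surfaces}
For a general phase, $A_f$ need not be positive. We show that $A_f*\omega$ is positive, where the convolution is in $\bx$. At distance $s\ge1$ from the axis, the negative part of $A_f$ has relative size $\eps_0s^{-1/2}$. The kernel $\omega$ has mass about $s^{-1/2}$ outside $B_{\sqrt s}$, and averaging over that region makes the current strictly positive. The second effect outweighs the first, much as in G\aa rding's inequality.

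\begin{proposition}\label{prop:positive}
There is $\eps_0=\eps_0(n)>0$ with the following property. Let $h$ be smooth with $\|h-|\xi|^2/2\|_{C^{2N+3}(\overline{B_2})}\le\eps_0$, and let $f\in C_c^\infty(B_1)$. Then $\tilde A=A_f*\omega$ is a positive current. For $\frac12\le s\le1$, its density $\tilde\mu$ satisfies $\tilde A[a_0,a]\gtrsim\tilde\mu|a|^2$ and
\begin{equation}\label{eq:twosided}
 |\cU_tf(x)|^2\,\mathbf 1_{|P|\le1}\lesssim\tilde\mu(\bt,\bx)\lesssim\int_{\R^d}|\cU_tf(x_1)|^2\,\omega(\bx-x_1)\,dx_1 .
\end{equation}
\end{proposition}
\begin{proof}
Convolution with $\omega$ preserves \eqref{eq:conserv}, and it takes Schwartz functions to functions that are $O(\omega)$. So $\tilde A$ is a current. The constants below depend only on $n$.

Fix $\bt=t+s\qi$ and $(a_0,a)$. Write $A$ for the scalar function $A_f[a_0,a]$ of $\bx$, and $A^0$ for the function obtained by putting $(\Gamma,\zeta)=(I,0)$ in \eqref{eq:form}. Let
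\begin{gather*}
 w_y(\xi)=(\pi s)^{-d/4}e^{-|X|^2/2},\qquad\mathsf g(z)=(\pi s)^{-d/2}e^{-|Z|^2},\\
 W(x,y)=\int e^{ix\cdot\xi}w_yf_t\,d\xi,\qquad W_b(x,y)=\frac12\int e^{ix\cdot\xi}w_yf_t\,\iota(X\cdot b)\,d\xi .
\end{gather*}
By \eqref{eq:model},
\begin{equation}\label{eq:A0}
 A^0=\mathsf g\,\bigl|W\,\iota(b_0-\tfrac12\qk Z\cdot b)+W_b\bigr|^2 .
\end{equation}
Note that $b_0$ depends on $y$, while $b$ is constant. Put $\mu^0=\mathsf g|W|^2$ and $\cB=\mu^0(|b_0|^2+|b|^2)$. Put also $\vs=\max\{1,\sqrt s\}$ and
\[
 \omega_\vs(\bx)=\vs^{-3d}\omega(\bx/\vs),\qquad\Xi(\bx)=\vs^{-d}s^{-d}\jp{x/\vs}^{-N}\jp{P/\sqrt s}^{-N}.
\]

We shall use the bounds
\begin{equation}\label{eq:kernels}
 \vs^{-1}\omega_\vs\le\omega,\qquad\Xi*\omega_\vs\lesssim\omega_\vs,\qquad\Xi*\omega\lesssim\omega_\vs .
\end{equation}
The first is immediate. The second follows from
\begin{equation}\label{eq:temperate}
 \omega_\vs(\bx-\by)\lesssim\omega_\vs(\bx)\jp{\by/\vs}^{3d+1}.
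\end{equation}
The third coincides with the second when $s\le1$. When $s\ge1$ we have $\Xi\le\omega_\vs$. In the integral $\int\omega_\vs(\bx-\by)\omega(\by)\,d\by$, the first factor is $O(\omega_\vs(\bx))$ for $|\by|\le\max\{\vs,|\bx|/2\}$, and the second factor is $O(\omega_\vs(\bx))$ for the other $\by$.

\step{Step 1: error kernels.}
Fix $\bx$. Say that a function $\mathcal R(\xi,\eta)$ on $B_2\times B_2$ has \emph{size} $\delta$ if
\[
 |\partial^\gamma\mathcal R|\le\delta\,\vs^{|\gamma|}e^{-(|X|^2+|X'|^2+|Z|^2)/8}\qquad(|\gamma|\le2N).
\]
Write $[\mathcal R]=s^{-d}\iint e^{ix\cdot(\xi-\eta)}\mathcal R\,f_t(\xi)\overline{f_t(\eta)}\,d\xi\,d\eta$. We claim that
\begin{equation}\label{eq:error}
\begin{aligned}
 |[\mathcal R]|&\lesssim\delta\,(\mu^0*\Xi)(\bx)&&\text{if $\mathcal R$ has size $\delta$},\\
 |[\mathcal R]|&\lesssim\delta\,(\cB*\Xi)(\bx)&&\text{if $\mathcal R$ has size $\delta(|b_0|^2+|b|^2)$}.
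\end{aligned}
\end{equation}

Let $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. Since $\int w_y(\xi)^2\,dy=1$, Fourier inversion gives
\[
 [\mathcal R]=s^{-d}\int\mathcal R_{y_1,y_2}(x-x_1,x-x_2)\,W(x_1,y_1)\overline{W(x_2,y_2)}\,dx_1\,dy_1\,dx_2\,dy_2,
\]
where
\[
 \mathcal R_{y_1,y_2}(x_1,x_2)=(2\pi)^{-2d}\iint e^{i(x_1\cdot\xi-x_2\cdot\eta)}(\chi w_{y_1})(\xi)\,(\chi w_{y_2})(\eta)\,\mathcal R\,d\xi\,d\eta .
\]
Each derivative of $\chi w_{y_l}$ costs a factor $O(\vs)$, and $\int_{B_2}e^{-|X|^2/16}d\xi\lesssim\vs^{-d}$. If $\mathcal R$ has size $\delta$, integration by parts therefore gives
\[
 |\mathcal R_{y_1,y_2}(x_1,x_2)|\lesssim\delta\,s^{-d/2}e^{-|Z|^2/8}\prod_{l=1}^2\vs^{-d}\jp{x_l/\vs}^{-N}e^{-|y-y_l|^2/(32s)}.
\]
By the Cauchy--Schwarz inequality,
\[
 |[\mathcal R]|\lesssim\delta\,\vs^{-d}s^{-d}e^{-|Z|^2/8}\iint\Bigl\langle\frac{x-x_1}\vs\Bigr\rangle^{-N}e^{-|y-y_1|^2/(32s)}|W(x_1,y_1)|^2\,dx_1\,dy_1 .
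\]
This proves the first line of \eqref{eq:error}. For the second, use $|b_0(y)|\le|b_0(y_1)|+|b|\,|y-y_1|/\sqrt s$ and absorb the extra factor in the Gaussian.

\step{Step 2: comparison with the model.}
We have $|X-X'|\sim\sqrt s\,|\xi-\eta|$, and $|\partial^\gamma X|+|\partial^\gamma X'|\lesssim\vs^{|\gamma|}$ for $\gamma\ne0$. The error formula for the trapezoidal rule gives
\[
 \zeta=-\frac{\sqrt s}2\int_0^1\theta(1-\theta)\,\nabla^3h\bigl(\eta+\theta(\xi-\eta)\bigr)(\xi-\eta,\xi-\eta)\,d\theta .
\]
Hence, for $|\gamma|\le2N$,
\[
 |\zeta|\lesssim\eps_0|X-X'|,\qquad|\partial^\gamma\zeta|\lesssim\eps_0\vs^{|\gamma|-1}\jp{X-X'}^2,\qquad|\partial^\gamma(\Gamma-I)|\lesssim\eps_0 .
\]
Let $\xi_0\in\overline{B_2}$ minimize $|s\nabla h(\xi_0)-y|$. Then $|\xi-\xi_0|\lesssim|X|/\sqrt s$ and $|\eta-\xi_0|\lesssim|X'|/\sqrt s$, so
\[
 \bigl|\partial^\gamma\bigl(\Gamma-\nabla^2h(\xi_0)\bigr)\bigr|\lesssim\eps_0\vs^{|\gamma|-1}(1+|X|+|X'|).
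\]

Let $\Gamma_0$ be $I$ or $\nabla^2h(\xi_0)$. Write $\cK_{\Gamma,\zeta}-\cK_{\Gamma_0,0}$ as the integral of the derivative of $\cK$ along the segment from $(\Gamma_0,0)$ to $(\Gamma,\zeta)$. If $\eps_0$ is small, the exponent in $\cK$ is at most $-\frac14(|X|^2+|X'|^2+|Z|^2)$ on this segment. Differentiation produces only polynomial factors in $X,X',Z$, together with the factors estimated above. So the difference has size $C\eps_0(|b_0|^2+|b|^2)$ for $\Gamma_0=I$, and size $C\eps_0\vs^{-1}(|b_0|^2+|b|^2)$ for $\Gamma_0=\nabla^2h(\xi_0)$. By \eqref{eq:error} and Lemma~\ref{lem:model},
\begin{equation}\label{eq:compare}
 |A-A^0|\le C\eps_0\,\cB*\Xi,\qquad A\ge-C\eps_0\vs^{-1}\,\cB*\Xi .
\end{equation}

\step{Step 3: averaging makes the model strictly positive.}
Integrate \eqref{eq:A0} over $|Z|\le1$. The terms that are odd in $Z$ vanish, and we get
\[
 \int_{|Z|\le1}A^0\,dz\sim|W\iota b_0+W_b|^2+|W|^2|b|^2 .
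\]
By \eqref{eq:temperate} and $\sqrt s\le\vs$, it follows that
\[
 A^0*\omega_\vs\gtrsim\bigl(\mathsf g\,|W\iota b_0+W_b|^2+\mu^0|b|^2\bigr)*\omega_\vs .
\]
The function $\mathsf g|W_b|^2$ equals $[\mathcal R]$ for a kernel of size $C|b|^2$. By \eqref{eq:error} and \eqref{eq:kernels}, $(\mathsf g|W_b|^2)*\omega_\vs\lesssim|b|^2\mu^0*\omega_\vs$. Since $\mu^0|b_0|^2\le2\mathsf g|W\iota b_0+W_b|^2+2\mathsf g|W_b|^2$, we conclude that
\begin{equation}\label{eq:room}
 A^0*\omega_\vs\ge c\,\cB*\omega_\vs .
\end{equation}

\step{Step 4: conclusion.}
Write $\omega=\vs^{-1}\omega_\vs+\omega'$, where $0\le\omega'\le\omega$. For the first part use \eqref{eq:room} and the first bound in \eqref{eq:compare}; for $\omega'$ use the second bound in \eqref{eq:compare}. By \eqref{eq:kernels},
\[
 A*\omega\ge\vs^{-1}(c-C\eps_0)\,\cB*\omega_\vs\ge\frac c2\,\vs^{-1}\,\cB*\omega_\vs
\]
if $\eps_0$ is small. Thus $\tilde A$ is positive.

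Now let $\frac12\le s\le1$, so that $\vs=1$. Taking $(a_0,a)=(1,0)$ in the last display and in \eqref{eq:compare} gives $\tilde\mu\sim\mu^0*\omega$. Since $\cB\ge\mu^0|a|^2$, we also get $\tilde A[a_0,a]\gtrsim\tilde\mu|a|^2$. For $|P|\le1$ the kernel $\mathcal R=1$ has size $O(1)$, so $|\cU_tf(x)|^2\lesssim\mu^0*\Xi\lesssim\mu^0*\omega$. Finally, $W(\cdot,y)$ is obtained from $\cU_tf$ by the Fourier multiplier $\chi w_y$. Hence $|W(x,y)|^2\lesssim e^{-c|y|^2}\bigl(|\cU_tf|^2*\jp\cdot^{-N}\bigr)(x)$, and the upper bound in \eqref{eq:twosided} follows from \eqref{eq:temperate}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Cover $\Sigma$ by finitely many small caps. An affine change of variables, which includes a parabolic rescaling, turns each cap into part of the graph over $B_1$ of a function $h$ as in Proposition~\ref{prop:positive}. This changes $R$ and the norms by factors that depend only on $\Sigma$. So it suffices to prove
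\begin{equation}\label{eq:goal}
 \int_{-R}^R\|\cU_tf\|_p^p\,dt\lesssim\log R
\end{equation}
for functions $f$ with the properties \eqref{eq:smooth}.

Let $F$ be the energy of $\tilde A$, let $T=R^{C_2}$ with $C_2$ large, and put $\bt_0=T+\qi$. Apply Proposition~\ref{prop:super} with $\vartheta=c\,\mathbf 1_{1/2\le s\le1}$, and drop the boundary term. A line is polar in $\R^3$, so $\mathcal G$ increases to $(4\pi|\bt-\bt_0|)^{-1}$ as $\delta\to0$ and $\Lambda\to\infty$. With the lower bound in \eqref{eq:twosided}, this gives
\begin{equation}\label{eq:below}
 F(\bt_0)\gtrsim\frac1T\int_{-R}^R\|\cU_tf\|_p^p\,dt .
\end{equation}

It remains to estimate $F(\bt_0)$ from above. Put $\rho=|\cU_Tf|^2$, so that $\int\rho\lesssim1$. If $C_2$ is large, stationary phase and \eqref{eq:smooth} give
\[
 |\cU_Tf(x)|\lesssim T^{-d/2}\bigl(|f(\xi_x)|+1\bigr)\ \ (|x|\le4T),\qquad|\cU_Tf(x)|\lesssim|x|^{-N}\ \ (|x|\ge4T).
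\]
Here $\nabla h(\xi_x)=x/T$, and the term $f(\xi_x)$ is absent if there is no such point in $B_1$. Hence $\int\rho^{1+1/d}\lesssim1/T$.

We apply Lemma~\ref{lem:upper} with $\sigma=1$, $r=8T$ and the profile $\beta(P)=c\int\omega(x,P)\,dx=c'\jp P^{-2d-1}$. By \eqref{eq:twosided} and Young's inequality in $x$,
\[
 \int_\V\tilde\mu^{1+1/d}\beta^{-1/d}\lesssim\int\beta(P)\,dP\int\rho^{1+1/d}\lesssim\frac1T .
\]
Outside $B_r$ we have $\tilde\mu\lesssim\omega$, by \eqref{eq:twosided} and the decay of $\rho$. So the integral of $\tilde\mu^{1+1/d}\mathsf w$ over that region is $O(r^{-2})$. Thus $F(\bt_0)\lesssim T^{-1}\log T$. Together with \eqref{eq:below}, this proves \eqref{eq:goal} and hence \eqref{eq:general}.

For the last assertion we use Tao's $\eps$-removal theorem \cite{Tao}; see \cite{Kim} for general surfaces. It states that if a compact smooth hypersurface has nonvanishing Gaussian curvature and $\|E_\Sigma f\|_{L^p(B_R)}\le C_\eps R^\eps\|f\|_{L^p(\Sigma)}$ for all $\eps>0$ and $R\ge1$, then $E_\Sigma\colon L^q(\Sigma)\to L^q(\R^n)$ is bounded for every $q>p$. Its hypothesis follows from \eqref{eq:general}.
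\end{proof}

\end{document}
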